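\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem*{MC}{Martin's conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\Sn}{\mathfrak S}
\newcommand{\bd}{\boldsymbol d}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\inv}{inv}
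\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Core truncation and Martin's conjecture]{Core truncation and counterexamples to Martin's conjecture on projective modules of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martin conjectured that, in a $p$-block of a symmetric group of weight $w<p$, every indecomposable projective module has radical length $2w+1$. We disprove this for every prime $p>100$, and show that the radical length can exceed $2w+1$ by a constant multiple of $p/(\log p)^2$. The counterexamples are induced from a $p$-core. Truncating by the core places their endomorphisms in a skew cyclotomic KLR algebra, where they can be computed with skew tableaux and divided differences in four variables.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the radical series of projective modules in blocks of symmetric groups with abelian defect groups. We use the core truncation of Muth, Nicewicz, Speyer and Sutton \cite{MNSS} to construct projective modules whose radical series are longer than has been conjectured.

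\subsection{Radical lengths in abelian defect}
Let $\kk$ be a field of characteristic $p>0$. A block of $\kk\Sn_n$ is determined by a $p$-core and a weight $w$, and its defect groups are abelian exactly when $w<p$. The \emph{radical length} of a module $M$ is the least $r$ with $\rad^rM=0$. The following conjecture is due to Martin; see \cite{Ma,T}.

\begin{MC}
In a block of $\kk\Sn_n$ of weight $w<p$, every indecomposable projective module has radical length $2w+1$.
\end{MC}

For $w=1$ this follows from the theory of Brauer trees. Scopes \cite{Sc} proved it for $w=2$, and Tan \cite{T} for $w=3$. It holds in RoCK blocks of every weight $w<p$, by work of Chuang--Kessar \cite{CK} and Chuang--Tan \cite{CT}. It also fits the KLR grading \cite{BK,HM}, in which the socle of an indecomposable projective module lies $2w$ degrees above its head. We know of no earlier counterexample.

\begin{ThmA}
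Martin's conjecture is false for every prime $p>100$. For each such $p$, some block of a symmetric group of weight $w<p$ has an indecomposable projective module of radical length at least $2w+2$.
\end{ThmA}

The conjecture cannot be repaired by changing the constant term.

\begin{ThmB}
There is an absolute constant $c>0$ with the following property. For every prime $p>100$, some block of a symmetric group of weight $w<p$ has an indecomposable projective module of radical length at least $2w+1+cp/(\log p)^2$.
\end{ThmB}

Both theorems are proved in \S\ref{sec:AB}. We do not decide the conjecture for the primes $5\le p<100$, nor whether $2w+1$ is always a lower bound.

\subsection{A criterion via divided differences}\label{sec:datum}
Let $H$ be the quotient of $\ZZ[x_1,\dots,x_4]$ by the ideal generated by the symmetric polynomials without constant term. This is the cohomology ring of the variety of flags in $\mathbb C^4$. The divided differences $\partial_if=(f-s_if)/(x_i-x_{i+1})$ act on $H$. Write $\int\colon H\to\ZZ$ for the divided difference of the longest element of $\Sn_4$, so that $\int x_1^3x_2^2x_3=1$.

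\begin{Definition}
A \emph{datum} of length $m$ is a sequence $\bd=(c_0,i_1,c_1,\dots,i_m,c_m)$ with $c_j\in\{0,1,2,3\}$, $i_j\in\{1,2,3\}$ and $\sum_jc_j=m+6$. Set
\[
w(\bd)=\sum_{j=0}^mc_j(4-c_j),\qquad
N(\bd)=\int x_1^{c_m}\partial_{i_m}x_1^{c_{m-1}}\cdots x_1^{c_1}\partial_{i_1}x_1^{c_0},
\]
where each operator acts on everything to its right. If $c_k>0$ and $\theta$ is an integral linear form in $x_1,\dots,x_4$, let $N_{k,\theta}(\bd)$ be the integer obtained on replacing the factor $x_1^{c_k}$ by $\theta x_1^{c_k-1}$. We call $\bd$ \emph{$p$-critical} if $N(\bd)$ is a nonzero multiple of $p$ and some $N_{k,\theta}(\bd)$ is prime to $p$.
\end{Definition}

\begin{ThmC}
Let $\bd$ be a $p$-critical datum of length $m$, and let $t\ge1$ satisfy $t(2m+3)\le p$. Then some $p$-block of a symmetric group of weight $w=t\,w(\bd)$ has an indecomposable projective module of radical length at least $2w+1+t$.
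\end{ThmC}

This is proved as Theorem~\ref{thm:length}, for an explicit module $P$. A product of $w$ endomorphisms of degree two is nonzero on $P$, and each factor maps $P$ into $\rad^2P$. Criticality allows us to choose $t$ of the factors so that they map $P$ into $\rad^3P$.

\begin{Example}\label{ex:intro}
There is a $101$-critical datum with $m=49$ and $w(\bd)=99$, given in Example~\ref{ex:101}. It yields an indecomposable projective module for $\Sn_{20455}$ in characteristic $101$, in a block of weight $99$. Its radical length is at least $200$, whereas the conjecture predicts $199$.
\end{Example}

\subsection{Core truncation and intersection forms}
Two ideas in the proof come from elsewhere. The first is from \cite{MNSS}: cutting a core off a block leaves a quotient of a KLR algebra, whose cell modules are skew Specht modules. There this is applied to RoCK blocks, to pass information from the block to the KLR algebra. We use it in the opposite direction and in other blocks, to compute maps between modules induced from a core.

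The second is from Williamson's disproof of the James conjecture \cite{W}. He realized iterated divided differences as intersection forms of rank one for Soergel bimodules, and obtained large primes from products of $2\times2$ matrices arising in four variables. The integers $N(\bd)$ and the operators in \S\ref{sec:primes} are modelled on his. A much smaller counterexample to the James conjecture for Hecke algebras has since been found by Speyer \cite{Sp}.

Those results concern composition multiplicities. To control radical lengths we need two further things. The intersection form must be placed at a projective module whose endomorphisms of degree two account for the whole weight of the block. We also need the first-order terms $N_{k,\theta}(\bd)$ of the form, which survive modulo $p$ when the form itself vanishes.

\section{Abacus combinatorics}\label{sec:comb}

Throughout, $p$ is an odd prime and $[4]=\{1,2,3,4\}$. For $M,S\subseteq[4]$ put
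\[
\overline S=[4]\setminus S,\qquad \langle M,S\rangle=\#\{(a,b)\in M\times S\mid a<b\}.
\]

\subsection{Words and tableaux}
Take an abacus with runners $0,\dots,p-1$. Choose four consecutive rows and number them $1,\dots,4$ in order of increasing position. We only consider displays in which all earlier rows are full and all later rows are empty. Each runner is then described by a subset of $[4]$, and we call the runner \emph{full} or \emph{empty} if this subset is $[4]$ or $\varnothing$. If every runner is full or empty, the display represents a $p$-core.

For $1\le i\le p-1$, sliding a bead from runner $i-1$ to runner $i$ adds a node to the partition. We rotate the names of the residues so that this node has residue $i$. Such a move can only take place in one of the four chosen rows.

A \emph{word} is a sequence of \emph{letters} $i^{(n)}$, with \emph{colour} $i\in[1,p-1]$ and \emph{thickness} $n$. We omit letters of thickness zero, write $i$ for $i^{(1)}$, and write $i^n$ for $n$ consecutive letters $i$. Two colours are \emph{adjacent} if they differ by one.

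Fix a starting core $\rho$. A \emph{tableau} for a word assigns to each letter $i^{(n)}$, from left to right, a set $S$ of $n$ rows in which a bead is moved from runner $i-1$ to runner $i$. If these runners carry the sets $M$ and $M'$ just before the move, we require $S\subseteq M\setminus M'$. The move has degree
\begin{equation}\label{eq:deg}
\langle M\setminus S,S\rangle-\langle M',S\rangle .
\end{equation}
The degree of a tableau is the sum of the degrees of its moves. Let $K_\lambda(\bu)=\sum q^{\deg}$, summed over the tableaux for $\bu$ that end at the partition $\lambda$.

When all letters have thickness one, these are the standard tableaux of shape $\lambda/\rho$ with residue sequence $\bu$, and \eqref{eq:deg} gives the degree of \cite{BKW}. Replacing a letter $i^{(n)}$ by $i^n$ multiplies $K_\lambda$ by the balanced quantum factorial $[n]_q!$.

\subsection{The two words of a datum}\label{sec:words}
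Fix a datum $\bd$ of length $m$, with $2m+3\le p$. Let $\rho$ be the core in which runner $1$ and runners $0,2,\dots,2m$ are full, and all others are empty. Put
\[
\bu=3^{(4)}5^{(4)}\cdots(2m+1)^{(4)}\;\;2^{(4)}4^{(4)}\cdots(2m+2)^{(4)}\;\;1^{(c_0)}3^{(c_1)}\cdots(2m+1)^{(c_m)}.
\]
We call the letters $(2j+1)^{(c_j)}$ \emph{terminal}.

The moves for the other letters are forced and have degree zero. They lead to the core $\sigma$ whose full runners are $0,2,\dots,2m+2$. A tableau for $\bu$ is therefore a tuple $C=(C_0,\dots,C_m)$ of subsets of $[4]$ with $|C_j|=c_j$. Distinct tuples end at distinct partitions $\lambda(C)$, and
\begin{equation}\label{eq:Ku}
K_{\lambda(C)}(\bu)=q^{\sum_j\langle\overline{C_j},C_j\rangle}.
\end{equation}
In $\lambda(C)$, runners $2j$ and $2j+1$ carry $\overline{C_j}$ and $C_j$. Its $p$-weight is thus
\begin{equation}\label{eq:wt}
\sum_j\big(\langle C_j,\overline{C_j}\rangle+\langle\overline{C_j},C_j\rangle\big)=w(\bd).
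\end{equation}

We define a second word $\bv$ by prescribing its subword on each pair of adjacent colours.
\begin{itemize}
\item On the colours $1,2$ the subword is $2\,2\,2\,1^{(c_0)}\,2$.
\item Let $1\le j\le m$. Let $(g_1,g_2,g_3)$ be $(1,1,2)$, $(1,2,1)$ or $(2,1,1)$, according as $i_j$ is $1$, $2$ or $3$. For $a=2j+1$ and $b=a\pm1$, the subword on the colours $a,b$ is
\[
a^{(g_1)}\,b^{g_1}\,a^{(g_2)}\,b^{g_2}\,a^{(g_3)}\,b^{g_3}
\]
with the terminal letter $a^{(c_j)}$ inserted. It goes at the end if $b=a-1$, and just before the last $b$ if $b=a+1$.
\end{itemize}
These prescriptions agree on each single colour, so such a word can be built by inserting one colour at a time. We fix one.

\subsection{Counting pairs of tableaux}

\begin{Proposition}\label{prop:count}
We have $\sum_\lambda K_\lambda(\bu)K_\lambda(\bv)\in1+q\ZZ[q]$.
\end{Proposition}

\begin{proof}
Consider a tableau for $\bv$ ending at $\lambda(C)$. The number of moves of a given colour in a given row depends only on $\rho$ and $\lambda(C)$. So each even colour moves every row once. Let $\pi_j\in\Sn_4$ list the rows moved by the four letters of colour $2j+2$, in order, and put $r_j=\pi_j(4)$.

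The letter $1^{(c_0)}$ moves $C_0$. Let $j\ge1$. Runner $2j$ starts full, and it receives a bead in every row before the terminal letter of colour $2j+1$. Hence every row is moved by a non-terminal letter of colour $2j+1$. These letters have total thickness four, so they move each row once, and the terminal letter moves $C_j$.

The composition $(g_1,g_2,g_3)$ cuts $[4]$ into three intervals. The moves on runner $2j$ are legal exactly when the three non-terminal letters move the images of these intervals under $\pi_{j-1}$. The moves on runner $2j+1$ are legal exactly when the same holds for $\pi_j$, and $r_j\notin C_j$. On runner $1$ the only condition is $r_0\notin C_0$.

Let $\tau_j$ be the transposition of the interval of size two. We have shown that the pairs of tableaux for $\bu$ and $\bv$ with a common end correspond to the tuples $(\pi_0,\dots,\pi_m;C)$ satisfying
\[
\pi_j\in\{\pi_{j-1},\pi_{j-1}\tau_j\}\quad(1\le j\le m),\qquad r_j\notin C_j\quad(0\le j\le m).
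\]

To find the degree of the tableau for $\bv$, charge the first term of \eqref{eq:deg} to runner $i-1$ and the second to runner $i$. Let $\delta_j(\pi)$ be $1$ if $\pi$ is decreasing on the support of $\tau_j$, and $0$ otherwise. Put
\[
e_j=\langle C_j,\{r_j\}\rangle-\langle\{r_j\},C_j\rangle=c_j-2\langle\{r_j\},C_j\rangle .
\]
Writing $\inv$ for the number of inversions, the charges are as follows, where $1\le j\le m$.
\[
\begin{array}{c|c}
\text{runner}&\text{charge}\\\hline
0&\langle\overline{C_0},C_0\rangle\\
1&\inv\pi_0+e_0\\
2j&\delta_j(\pi_{j-1})-1+\langle\overline{C_j},C_j\rangle\\
2j+1&\delta_j(\pi_j)+e_j\\
2m+2&\inv\pi_m-6
\end{array}
\]
For instance, on runner $2j$ a set $S$ leaves a full runner, contributing $\langle\overline S,S\rangle$. It is then refilled one row at a time. This contributes $-\langle\overline S,S\rangle$, and a further $-1$ if two rows are refilled in increasing order.

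Now add the exponent in \eqref{eq:Ku}, and use $\inv\pi_j-\inv\pi_{j-1}=\delta_j(\pi_j)-\delta_j(\pi_{j-1})$. The pair of tableaux has total degree
\[
2\inv\pi_0+2\sum_{j=1}^m\delta_j(\pi_j)+2\sum_{j=0}^m\langle\overline{C_j}\setminus\{r_j\},C_j\rangle+\Big(\sum_jc_j-m-6\Big).
\]
The last bracket is zero, so the degree is non-negative. It is zero exactly when every $\pi_j$ is the identity and every $C_j$ is $\{1,\dots,c_j\}$.
\end{proof}

\section{KLR algebras and core truncation}

Since $\mathbb F_p$ is a splitting field for symmetric groups, we may take $\kk=\mathbb F_p$. Homomorphism spaces include maps of all degrees, and a subscript denotes a homogeneous component.

\subsection{Skew cyclotomic KLR algebras}
Let $R_\beta$ be the KLR algebra of type ${\tt A}^{(1)}_{p-1}$, with the presentation used in \cite[\S6]{MNSS}, and let $R^\Lambda_\beta$ be its level one cyclotomic quotient. By \cite{BK}, a nonzero $R^\Lambda_\beta$ is isomorphic to the block of the symmetric group containing the partitions of content $\beta$. If $\rho$ is a $p$-core of content $\omega$, then $R^\Lambda_\omega$ is a matrix algebra. Fix a homogeneous primitive idempotent $\varepsilon$ in it.

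\begin{Theorem}[{\cite[Theorem D and \S7]{MNSS}}]\label{thm:trunc}
The map $x\mapsto\varepsilon\otimes x$ is a surjection of graded algebras
\[
R_\beta\longrightarrow(\varepsilon\otimes1_\beta)\,R^\Lambda_{\omega+\beta}\,(\varepsilon\otimes1_\beta).
\]
The target is a graded cellular algebra. Its cell modules are the skew Specht modules $S^{\lambda/\rho}$ of content $\beta$, which have homogeneous bases indexed by standard $\lambda/\rho$-tableaux.
\end{Theorem}

Let $F_i^{(n)}$ and $E_i^{(n)}$ be the divided powers of $i$-induction and $i$-restriction, graded so that $F_i^n\cong[n]_q!\,F_i^{(n)}$. For a core $\rho$ as in \S\ref{sec:comb} and a word $\boldsymbol a=a_1^{(n_1)}\cdots a_r^{(n_r)}$, define the projective module
\[
P_\rho(\boldsymbol a)=F_{a_r}^{(n_r)}\cdots F_{a_1}^{(n_1)}(R^\Lambda_\omega\varepsilon).
\]

\begin{Corollary}\label{cor:dim}
For words $\boldsymbol a,\boldsymbol b$ of the same content, $\Hom(P_\rho(\boldsymbol a),P_\rho(\boldsymbol b))$ has graded dimension $\sum_\lambda K_\lambda(\boldsymbol a)K_\lambda(\boldsymbol b)$.
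\end{Corollary}

\begin{proof}
If all letters have thickness one, the space is $(\varepsilon\otimes1_{\boldsymbol a})R^\Lambda_{\omega+\beta}(\varepsilon\otimes1_{\boldsymbol b})$, and Theorem~\ref{thm:trunc} applies. In general, divide by quantum factorials.
\end{proof}

\subsection{Integral forms}\label{sec:integral}
The presentation of $R^\Lambda_\beta$ makes sense over the $p$-adic integers $\ZZ_p$. The resulting algebra is a finitely generated $\ZZ_p$-module \cite[\S4]{KK}. It is free, because its dimensions over $\mathbb F_p$ and $\mathbb Q_p$ agree \cite{HM}. Lifting $\varepsilon$ to an idempotent of degree zero, we obtain projective lifts of the modules $P_\rho(\boldsymbol a)$. Their homomorphism spaces are free over $\ZZ_p$, and reduce modulo $p$ to those of Corollary~\ref{cor:dim}.

\subsection{Splitting and crossing}
A letter $i^{(n)}$ carries $n$ polynomial generators of $R_\beta$, each of degree two, which we call its \emph{dots}. The following maps between the modules $P_\rho(\boldsymbol a)$ are standard consequences of the KLR and nil-Hecke relations, and are defined integrally; see \cite[\S2]{KL} and \cite[\S2]{KLMS}.
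\begin{enumerate}
\item[(M1)] A polynomial that is symmetric in the dots of each letter acts as an endomorphism.
\item[(M2)] If $n=g_1+\dots+g_l$, there is a \emph{split} from $i^{(n)}$ to $i^{(g_1)}\cdots i^{(g_l)}$, and a \emph{merge} in the other direction. Each has degree $-\sum_{a<b}g_ag_b$. For $f$ as in (M1), the composite $\text{merge}\circ f\circ\text{split}$ is, up to a fixed sign, the Gysin push-forward of $f$ along the partial flag variety of type $(g_1,\dots,g_l)$. This push-forward is linear over symmetric polynomials in the $n$ dots and over the dots of other letters.
\item[(M3)] For $i\ne j$ there is a \emph{crossing} from $i^{(a)}j^{(b)}$ to $j^{(b)}i^{(a)}$, which commutes with the maps (M1). If $i,j$ are adjacent, it has degree $ab$, and crossing back gives $\pm\prod(x-y)$, where $x$ and $y$ run over the dots of the two letters. Otherwise it has degree zero, and crossing back gives the identity.
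\end{enumerate}

\section{Projective modules with long radical series}

Fix $\bd$ and $t$ as in Theorem C. Place $t$ copies of the configuration of \S\ref{sec:words} on disjoint groups of $2m+3$ consecutive runners, and leave the remaining runners empty. We continue to write $\rho$ and $\sigma$ for the two resulting cores.

Let $P$ be the module $P_\rho(\boldsymbol a)$, where $\boldsymbol a$ is the concatenation of the $t$ translates of $\bu$. By \eqref{eq:wt}, it lies in a block of weight $w=t\,w(\bd)$. Colours from different groups are not adjacent, so their letters may be interchanged by (M3).

Let $I$ be the set of colours of the terminal letters of positive thickness. No two of them are adjacent. For $i\in I$, let $n_i$ be the thickness of the terminal letter, put $d_i=n_i(4-n_i)$, and let $h_i\in\End(P)_2$ be the sum of its dots. Thus $w=\sum_{i\in I}d_i$.

\subsection{The endomorphism ring}

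\begin{Lemma}\label{lem:end}
Homogeneous symmetric polynomials of positive degree in the dots of a non-terminal letter act as zero on $P$ and on its lift. The dots of the terminal letters induce an isomorphism
\[
\bigotimes_{i\in I}H^*(\Gr(n_i,4);\kk)\cong\End(P).
\]
In particular, $P$ is indecomposable, $h_i^{d_i+1}=0$ for all $i\in I$, and $\prod_{i\in I}h_i^{d_i}\neq0$.
\end{Lemma}

\begin{proof}
Move all terminal letters to the end, and let $P'$ be the module defined by the remaining word. That word has a single tableau, which has degree zero and ends at $\sigma$. By Corollary~\ref{cor:dim}, $P'$ and its lift have only scalar endomorphisms. This gives the first claim. It also shows that $P'$ is the simple projective module labelled by $\sigma$, so that $P\cong\prod_iF_i^{(n_i)}P'$.

Apply Theorem~\ref{thm:trunc} to $\sigma$. As the colours in $I$ are pairwise non-adjacent, $\End(P)$ is generated by the symmetric polynomials in the dots of the terminal letters. By Corollary~\ref{cor:dim}, $\End(F_iP')$ has graded dimension $1+q^2+q^4+q^6$, so its dot has fourth power zero. Hence the nil-Hecke algebra acts on $F_i^{n_i}P'$ through its cyclotomic quotient of level four. This quotient is a matrix algebra over $H^*(\Gr(n_i,4);\kk)$; see \cite[\S5]{L}.

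We obtain a surjection from the tensor product onto $\End(P)$. Both sides have dimension $\prod_i\binom4{n_i}$, by \eqref{eq:Ku}. Finally, $\pm h_i$ is the hyperplane class of a Grassmannian of dimension $d_i$ and degree $1$ or $2$, and $p$ is odd.
\end{proof}

The next lemma uses a theorem of Geranios, Kleshchev and Morotti \cite{GKM}: if $p>2$ and $D$ is a simple $\kk\Sn_n$-module in a block of weight at most $7$, then $\Ext^1(D,D)=0$. We need only weights $3$ and $4$. The statement for all weights is the Kleshchev--Martin conjecture, of which a proof is given in the recent preprint \cite{KM}.

\begin{Lemma}\label{lem:two}
We have $h_i(P)\subseteq\rad^2P$ for all $i\in I$.
\end{Lemma}

\begin{proof}
Write $P\cong GP_i$, where $P_i=F_i^{(n_i)}P'$ and $G=\prod_{j\ne i}F_j^{(n_j)}$. As in Lemma~\ref{lem:end}, $P_i$ is indecomposable. Let $D$ and $D_i$ be the heads of $P$ and $P_i$.

The block of $P_i$ has weight $d_i\le4$, so $\Ext^1(D_i,D_i)=0$. Hence the projective cover $Y$ of $\rad P_i$ satisfies $\Hom(Y,D_i)=0$. The nilpotent endomorphism $h_i$ of $P_i$ factors through $Y$. So the endomorphism $h_i$ of $P$ factors through the projective module $GY$.

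Up to shift, the right adjoint of $G$ is $G^*=\prod_{j\ne i}E_j^{(n_j)}$, and its factors commute. Every Specht factor of $P$ has exactly $n_j$ removable $j$-nodes, so $E_j^{n_j+1}$ kills $P$ and hence $D$. If a simple module is killed by $E_j^{n+1}$, then its image under $E_j^{(n)}$ is simple or zero \cite[Proposition 5.20]{CR}. Thus $G^*D$ is simple or zero. Since $\Hom(P_i,G^*D)\cong\Hom(P,D)\ne0$, we have $G^*D\cong D_i$.

It follows that $\Hom(GY,D)\cong\Hom(Y,D_i)=0$, so $P$ is not a summand of $GY$. Therefore both maps $P\to GY\to P$ have image in the radical.
\end{proof}

\subsection{An intersection form and its first-order term}
Fix one of the $t$ groups of runners, and number its colours as in \S\ref{sec:words}. Let $X$ be defined like $P$, with $\bv$ in place of $\bu$ in this group. Tableaux in different groups are independent, and their degrees add. So Proposition~\ref{prop:count}, \eqref{eq:Ku} and Corollary~\ref{cor:dim} give
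\begin{equation}\label{eq:rankone}
\dim\Hom(P,X)_0=\dim\Hom(X,P)_0=1.
\end{equation}

Define $\alpha\colon P\to X$ over $\ZZ_p$ as follows. Split each letter $(2j+2)^{(4)}$ of $\bu$ into four letters. Split each letter $(2j+1)^{(4)}$ according to its composition $(g_1,g_2,g_3)$. Then rearrange the letters into $\bv$ by a shortest sequence of crossings. Letters of the same colour never cross. Let $\alpha'\colon X\to P$ consist of the reverse crossings followed by the merges.

The splits have total degree $-6(m+1)-5m$, and the crossings have total degree $10m+\sum_jc_j$. Since $\sum_jc_j=m+6$, both $\alpha$ and $\alpha'$ have degree zero.

In $\bv$, name the dots of colour $2j+2$ as $x^{(j)}_4,x^{(j)}_3,x^{(j)}_2,x^{(j)}_1$ from left to right. A linear form $\theta$ evaluated at $x^{(k)}$ gives an endomorphism $\theta^{(k)}$ of $X$ of degree two.

\begin{Lemma}\label{lem:form}
Over $\ZZ_p$ we have $\alpha'\alpha=\pm N(\bd)\,\mathrm{id}_P$. If $c_k>0$, then $\alpha'\theta^{(k)}\alpha$ is a linear combination of the $h_i$ belonging to the chosen group, in which $h_{2k+1}$ has coefficient $\pm N_{k,\theta}(\bd)$.
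\end{Lemma}

\begin{proof}
Name the non-terminal dots of colour $2j+1$ as $y^{(j)}_4,\dots,y^{(j)}_1$ from left to right. Put
\[
\Delta_i(x,y)=\prod_{\substack{a>b\\(a,b)\ne(i+1,i)}}(x_a-y_b),\qquad \phi_j(x)=\prod_z(x_1-z),
\]
where $z$ runs over the dots of the terminal letter of colour $2j+1$. By (M3), the crossings in $\alpha$ and $\alpha'$ together give
\[
\pm\prod_{j=1}^m\Delta_{i_j}(x^{(j-1)},y^{(j)})\,\Delta_{i_j}(x^{(j)},y^{(j)})\ \prod_{j=0}^m\phi_j(x^{(j)}).
\]
By (M2), $\alpha'\alpha$ is the push-forward of this polynomial in all the sets of variables $x^{(j)}$ and $y^{(j)}$. For $\alpha'\theta^{(k)}\alpha$, we first multiply by $\theta(x^{(k)})$.

By Lemma~\ref{lem:end}, we may compute modulo the symmetric polynomials without constant term in each of these sets. So $x^{(j)}$ gives a copy of $H$, and $y^{(j)}$ gives a copy of the invariant ring $H^{s_i}$ with $i=i_j$. The latter is the cohomology of a partial flag variety. Its push-forward $\int_i$ satisfies $\int=\pm\int_i\partial_i$.

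Up to sign, $\Delta_i$ is the class of the diagonal of this partial flag variety. Indeed, two partial flags $V_\bullet$ and $V'_\bullet$ are made equal by the successive vanishing of the natural maps $V_b/V_{b-1}\to\mathbb C^4/V'_b$, and $\pm\Delta_i$ is the product of the corresponding Euler classes. Hence, for $f\in H$ and $g\in H^{s_i}$,
\[
\int f(x)\Delta_i(x,y)=\pm(\partial_if)(y),\qquad \int_ig(y)\Delta_i(x,y)=\pm g(x).
\]
Here the first push-forward is in $x$, the second is in $y$, and the signs do not depend on $f$ or $g$.

Push forward in the order $x^{(0)},y^{(1)},x^{(1)},\dots,x^{(m)}$. This gives
\[
\alpha'\alpha=\pm\int\phi_m\partial_{i_m}\phi_{m-1}\cdots\partial_{i_1}\phi_0,
\]
and the same formula holds for $\alpha'\theta^{(k)}\alpha$ with $\theta\phi_k$ in place of $\phi_k$. These expressions are homogeneous polynomials in the terminal dots, of degrees zero and one respectively. The lemma follows from the expansion $\phi_j=x_1^{c_j}-h_{2j+1}x_1^{c_j-1}+\cdots$.
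\end{proof}

\begin{Proposition}\label{prop:three}
There is a nonzero $\kk$-linear combination $\eta$ of the $h_i$ belonging to the chosen group such that $\eta(P)\subseteq\rad^3P$.
\end{Proposition}

\begin{proof}
Choose $k$ and $\theta$ with $p\nmid N_{k,\theta}(\bd)$, and let $\eta$ be the reduction of $\alpha'\theta^{(k)}\alpha$ modulo $p$. It is nonzero by Lemmas~\ref{lem:end} and~\ref{lem:form}.

Over $\ZZ_p$, decompose $X$ into graded indecomposable summands. Their reductions are indecomposable, since idempotents lift. By \eqref{eq:rankone} and \S\ref{sec:integral}, exactly one summand receives a nonzero map of degree zero from $P$, and exactly one has a nonzero map of degree zero to $P$. These are the same summand $Q$, because $\alpha'\alpha=\pm N(\bd)\,\mathrm{id}_P\ne0$.

Reducing modulo $p$, we obtain a factorization
\begin{equation}\label{eq:factor}
\eta\colon\ P\xrightarrow{\ \alpha\ }Q\xrightarrow{\ \vartheta\ }Q\xrightarrow{\ \alpha'\ }P,
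\end{equation}
where $\vartheta$ is the component of $\theta^{(k)}$ from $Q$ to $Q$.

Suppose that $Q$ is isomorphic to a grading shift of $P$. There are nonzero maps of degree zero in both directions, and $\End(P)$ is non-negatively graded, so the shift is zero. Then $\alpha$ and $\alpha'$ are scalars, and both are nonzero since $\eta\neq0$. This contradicts $p\mid N(\bd)$.

So $P$ and $Q$ are non-isomorphic indecomposable projective modules, and $\alpha$ and $\alpha'$ have image in the radical. So does $\vartheta$, which has positive degree and is therefore nilpotent.
\end{proof}

\subsection{The radical length}
The next result gives Theorem C.

\begin{Theorem}\label{thm:length}
The indecomposable projective module $P$ satisfies $\rad^{2w+t}P\neq0$.
\end{Theorem}

\begin{proof}
Apply Proposition~\ref{prop:three} to each group of runners, to obtain $\eta_1,\dots,\eta_t$. For each $l$, choose a colour $a_l$ such that $h_{a_l}$ has nonzero coefficient in $\eta_l$. In the product $\prod_{i\in I}h_i^{d_i}$, replace one factor $h_{a_l}$ by $\eta_l$, for each $l$.

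Since $h_i^{d_i+1}=0$, and the $\eta_l$ involve disjoint sets of colours, this only multiplies the product by a nonzero scalar. So the new product is nonzero, by Lemma~\ref{lem:end}. It has $w-t$ factors mapping $P$ into $\rad^2P$, by Lemma~\ref{lem:two}, and $t$ factors mapping $P$ into $\rad^3P$. Its image therefore lies in $\rad^{2w+t}P$.
\end{proof}

\begin{Remark}
The full Kleshchev--Martin statement \cite{KM} gives $\vartheta(Q)\subseteq\rad^2Q$ in \eqref{eq:factor}. With it, the bound in Theorem C improves to $2w+1+2t$. We do not use this.
\end{Remark}

\section{Critical data from continued fractions}\label{sec:primes}

\subsection{The Euclidean algorithm via divided differences}
Put $\varpi_i=x_1+\dots+x_i\in H$. For $c=1,2,3$, let $T_c$ be the operator $\partial_c\cdots\partial_1x_1^c$, which preserves degrees.

\begin{Lemma}\label{lem:ops}
The operators $A=T_2T_1$ and $B=T_2T_3T_1$ satisfy
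\[
A(a\varpi_1+b\varpi_3)=a\varpi_1+(a+b)\varpi_3,\qquad B(a\varpi_1+b\varpi_3)=b\varpi_1+(a+b)\varpi_3 .
\]
\end{Lemma}

\begin{proof}
The element $\partial_c\cdots\partial_1(x_1^r)$ is the complete symmetric polynomial of degree $r-c$ in $x_1,\dots,x_{c+1}$. Together with the Leibniz rule and $\varpi_4=0$, this gives
\[
\begin{array}{c|ccc}
&\varpi_1&\varpi_2&\varpi_3\\\hline
T_1&\varpi_2&\varpi_2&\varpi_3\\
T_2&\varpi_3&\varpi_1+\varpi_3&\varpi_3\\
T_3&0&\varpi_1&\varpi_2
\end{array}
\]
For example, $T_2\varpi_2=\partial_2(\varpi_2^2)$ and $T_3\varpi_3=\partial_3(\varpi_3^2)$, while $T_3\varpi_2=\partial_3\big((x_1+x_3)\varpi_3\big)=x_1+\varpi_4$. The formulas follow by composition.
\end{proof}

For $1\le a<p$, write $p/a=[k_1,\dots,k_\ell]$ as a continued fraction with $k_\ell\ge2$, and put $s=k_1+\dots+k_\ell$.

\begin{Proposition}\label{prop:cf}
For each $a$ with $1\le a<p$ there is a $p$-critical datum $\bd$, of length $m$, with
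\[
w(\bd)=7s+3\ell+4,\qquad 2m+3=6(s+\ell)-1 .
\]
\end{Proposition}

\begin{proof}
Run the subtractive Euclidean algorithm backwards from $(1,1)$ to $(a,p)$. By Lemma~\ref{lem:ops}, this gives a product $W$ of $s-\ell$ factors $A$ and $\ell-1$ factors $B$ with $W(\varpi_1+\varpi_3)=a\varpi_1+p\varpi_3$. Note that $T_2\partial_1(x_1^2)=\varpi_1+\varpi_3$.

Expand the operator
\[
x_1^3\,\partial_1\,x_1^3\,W\,T_2\,\partial_1\,x_1^2,
\]
inserting $x_1^0$ between consecutive divided differences. It has the form $x_1^{c_m}\partial_{i_m}\cdots\partial_{i_1}x_1^{c_0}$ and raises degree by six, so it defines a datum $\bd$.

Each factor $A$ contributes $7$ to $w(\bd)$ and $3$ to $m$. Each factor $B$ contributes $10$ and $6$. The remaining factors contribute $14$ and $4$. This gives the two formulas.

In $H$ we have $x_1^4=0$ and
\[
\int x_1^3\partial_1(x_1^3\varpi_3)=\int x_1^3x_2^2(x_2+x_3)=1.
\]
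Therefore
\begin{align*}
N(\bd)&=\int x_1^3\partial_1\big(x_1^3(a\varpi_1+p\varpi_3)\big)=p,\\
N_{m-1,\varpi_3}(\bd)&=\int x_1^3\partial_1\big(x_1^2\varpi_3(a\varpi_1+p\varpi_3)\big)\equiv a\pmod p .
\end{align*}
So $\bd$ is $p$-critical.
\end{proof}

\begin{Example}\label{ex:101}
We return to Example~\ref{ex:intro}, taking $p=101$ and $a=30$. Applying $A,B,B,A,B,B,A,B,A,A$ in turn to the pair of coefficients $(1,1)$ gives
\[
(1,2),\ (2,3),\ (3,5),\ (3,8),\ (8,11),\ (11,19),\ (11,30),\ (30,41),\ (30,71),\ (30,101).
\]
Here $m=49$ and $w(\bd)=99$. The core $\sigma$ has full runners $0,2,\dots,100$, so its size is $4\cdot1275+6\cdot50\cdot51=20400$. The terminal letters add $m+6=55$ nodes, so $P$ is a module for $\Sn_{20455}$.
\end{Example}

\subsection{Proofs of Theorems A and B}\label{sec:AB}

\begin{proof}[Proof of Theorem A]
By Theorem C with $t=1$ and Proposition~\ref{prop:cf}, it suffices to find $a$ such that
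\begin{equation}\label{eq:need}
7s+3\ell+4<p,\qquad 6(s+\ell)-1\le p .
\end{equation}
Both inequalities hold if $7(s+\ell)<p$.

For coprime $1\le a<b$, let $\kappa(b/a)$ be the value of $s+\ell$ for the fraction $b/a$. We claim that $\kappa(b/a)\le b+\min(a,2)$. This is an equality if $a=1$. Otherwise write $b=ka+r$ with $1\le r<a$. By induction,
\[
\kappa(b/a)=k+1+\kappa(a/r)\le k+1+a+r\le ka+2+r=b+2 .
\]

Now take $a=\lceil\sqrt p\,\rceil$. One step of the algorithm, followed by the claim, gives
\[
\kappa(p/a)\le\lfloor p/a\rfloor+1+(a+2)\le2\sqrt p+4.
\]
Since $14\sqrt p+28<p$ for $p\ge251$, this deals with all such $p$.

Next let $p=24k+r$ with $k\ge5$ and $r\in\{5,7,11,13,17,19\}$, and take $a=24$. Each of the six fractions $24/r$ has at most four partial quotients, with sum at most nine. So $s\le k+9$ and $\ell\le5$. The left sides in \eqref{eq:need} are then at most $7k+82$ and $6k+83$, and both are less than $24k$.

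Ten primes above $100$ remain. They are covered by the following table.
\[
\begin{array}{c|c|l|c|c}
p&a&p/a&7s+3\ell+4&6(s+\ell)-1\\\hline
101&30&[3,2,1,2,1,2]&99&101\\
103&24&[4,3,2,3]&100&95\\
107&31&[3,2,4,1,2]&103&101\\
109&33&[3,3,3,3]&100&95\\
113&35&[3,4,2,1,2]&103&101\\
167&35&[4,1,3,2,1,2]&113&113\\
191&35&[5,2,5,3]&121&113\\
193&35&[5,1,1,17]&184&167\\
239&35&[6,1,4,1,5]&138&131\\
241&35&[6,1,7,1,3]&145&137
\end{array}
\]
Thus \eqref{eq:need} can be satisfied for every prime $p>100$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Yao and Knuth \cite{YK} proved that the sum of all partial quotients of the fractions $a/n$, for $1\le a\le n$, is $O(n(\log n)^2)$. So there is an absolute constant $c'$ such that, for every prime $p$, some $a$ with $1\le a<p$ has $s\le c'(\log p)^2$.

For the corresponding datum, both $w(\bd)$ and $2m+3$ are at most $14s$. When $p$ is large, apply Theorem C with $t=\lfloor(p-1)/(14s)\rfloor$. Then $w<p$ and $t\ge p/(28c'(\log p)^2)$. The finitely many remaining primes $p>100$ are covered by Theorem A, after decreasing the constant.
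\end{proof}

\section*{Index of notation}

\begin{center}
\begin{tabular}{lll}
$H,\ \partial_i,\ \int$ & the coinvariant ring and its divided differences & \S\ref{sec:datum}\\
$\bd,\ w(\bd),\ N(\bd),\ N_{k,\theta}(\bd)$ & a datum and its invariants & \S\ref{sec:datum}\\
$\langle M,S\rangle,\ K_\lambda$ & the pair count and the graded count of tableaux & \S\ref{sec:comb}\\
$\rho,\ \sigma,\ \bu,\ \bv$ & the cores and words of a datum & \S\ref{sec:words}\\
$P_\rho(\boldsymbol a)$ & the projective module induced from $\rho$ along $\boldsymbol a$ & \S3.1\\
$P,\ X,\ h_i,\ \alpha,\ \alpha'$ & the modules and maps of the construction & \S4\\
$T_c,\ A,\ B$ & operators on linear forms & \S\ref{sec:primes}
\end{tabular}
\end{center}

\end{document}
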